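\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\e}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\uvp}{\underline{\varphi}}
\newcommand{\ddb}{\sqrt{-1}\partial\bar\partial}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\can}{\mathrm{can}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\V}{\mathcal{V}}

\begin{document}
\title[K\"ahler-Ricci flow across singular fibers]{H\"older Convergence of the K\"ahler-Ricci Flow across Singular Fibers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
On a compact K\"ahler manifold with semi-ample canonical bundle, the normalized K\"ahler-Ricci flow is known to converge smoothly away from the singular fibers of the Iitaka fibration. We prove that the evolving metrics converge in $C^\alpha$ on a full neighborhood of every fiber with canonical singularities, singular points included. If all fibers are of this kind, the convergence holds on the whole manifold and is exponentially fast. Both the hypothesis and the finiteness of the regularity are necessary: where the fibration has a local section, a uniform upper bound for the metrics forces the fiber to be canonical, and smooth convergence fails at every singular point. The H\"older estimate also holds for collapsing Calabi-Yau metrics.
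\end{abstract}

\maketitle

\section{Introduction}

Let $(X,\omega_0)$ be a compact K\"ahler manifold whose canonical bundle is semi-ample. This article concerns the solution of the normalized K\"ahler-Ricci flow
\begin{equation}\label{NKRF}
\partial_t\omega=-\Ric(\omega)-\omega,\qquad \omega(0)=\omega_0,
\end{equation}
which exists for all $t\geq0$. Let $f:X\to\Sigma$ be the Iitaka fibration. We write $\dim\Sigma=m$ and $\dim X=N=m+n$, and assume $m,n>0$. Let $S\subset\Sigma$ consist of the singular points of $\Sigma$ and the critical values of $f$. For $y\notin S$ the fiber $X_y=f^{-1}(y)$ is a Calabi-Yau manifold.

Song-Tian \cite{ST07,ST12} proved that $\omega(t)$ converges as currents to $f^*\omega_\can$, where $\omega_\can$ is a twisted K\"ahler-Einstein metric on $\Sigma\setminus S$. They conjectured that the convergence is smooth on compact subsets of $f^{-1}(\Sigma\setminus S)$. On such sets, Fong-Zhang \cite{FZ} bounded the metrics and Tosatti-Weinkove-Yang \cite{TWY} proved $C^0$-convergence. Fong-Lee \cite{FL} obtained estimates of all orders when the regular fibers are biholomorphic to each other, and Chu-Lee \cite{CL} obtained $C^\alpha$-convergence in general. The conjecture was settled by Hein-Lee-Tosatti \cite{HLT}, following the work of Hein-Tosatti \cite{HT} on Calabi-Yau metrics.

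These estimates degenerate as one approaches $f^{-1}(S)$. The known global results, such as the scalar curvature bound of Song-Tian \cite{ST16} and the Gromov-Hausdorff convergence of Lee-Tosatti-Zhang \cite{LTZ}, do not control the metric tensor there. For Calabi-Yau metrics, gluing describes the singular fibers of elliptic K3 surfaces \cite{GW,CVZ} and of threefolds with a Lefschetz K3 fibration \cite{Li19}. For Calabi-Yau metrics collapsing to a curve along fibers with canonical singularities, Y.~Li \cite{Li21,Li23} proved a uniform bound for the rescaled fiber diameters, and an upper bound for the metrics which blows up at the critical points of $f$.

Our goal is to decide when the metric tensors converge at a singular fiber. We call $X_y$ \emph{canonical} if $y$ is a smooth point of $\Sigma$ and the scheme-theoretic fiber $X_y$ is normal, of dimension $n$, with at worst canonical singularities. The singularities need not be isolated. All H\"older norms are taken with respect to $\omega_0$.

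\begin{thm}\label{main}
Suppose that $X_y$ is canonical. Then there are a neighborhood $B$ of $y$ and $\alpha\in(0,1)$ such that $\omega_\can$ extends to a $C^\alpha$ K\"ahler metric on $B$ and
\[
\omega(t)\longrightarrow f^*\omega_\can\quad\text{in }C^\alpha(f^{-1}(B))\quad\text{as }t\to\infty .
\]
If every fiber is canonical, then there are $\alpha\in(0,1)$ and $C$ such that
\[
\|\omega(t)-f^*\omega_\can\|_{C^\alpha(X)}\leq Ce^{-\alpha t}\quad\text{for all }t\geq0.
\]
\end{thm}

There is no restriction on $m$, $n$ or the initial class, and $X$ need not be projective. To our knowledge, even the bound $\omega(t)\leq C\omega_0$ at the singular points of $X_y$ is new. Ordinary double points of dimension at least two are canonical, so we obtain the following.

\begin{cor}
If $f$ is a Lefschetz fibration over a curve and $n\geq2$, then $\omega(t)$ converges to $f^*\omega_\can$ exponentially fast in $C^\alpha(X)$.
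\end{cor}

This applies to a general hypersurface of bidegree $(d,n+2)$ in $\CP^1\times\CP^{n+1}$ with $d\geq3$ and $n\geq2$. Our next result shows that the flow detects canonical singularities exactly.

\begin{thm}\label{converse}
Suppose that $f$ has a holomorphic section over a neighborhood of $y\in\Sigma$. Then the following are equivalent:
\begin{enumerate}
\item[(i)] $X_y$ is canonical;
\item[(ii)] $\omega(t)$ converges in $C^\alpha$ near $X_y$ for some $\alpha>0$;
\item[(iii)] $\omega(t_j)\leq C\omega_0$ near $X_y$ for some $C$ and some sequence $t_j\to\infty$.
\end{enumerate}
If $m=1$, the same holds without a section, with {\rm(i)} replaced by the condition that $X_y=kY$ for some $k\geq1$ and some normal divisor $Y$ with canonical singularities.
\end{thm}

In contrast with \cite{FL,HLT}, only finitely many derivatives can be bounded at a singular point.

\begin{thm}\label{nonsmooth}
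Let $p$ be a singular point of a canonical fiber. Then
\[
|\omega(t)-f^*\omega_\can|_{\omega_0}(p)\geq c\,e^{-nt/(n+1)}
\]
for some $c>0$, and the $C^{2n+2}$-norm of $\omega(t)$ on any neighborhood of $p$ tends to infinity.
\end{thm}

Our estimate is local over the base and covers static solutions as well.

\begin{thm}\label{CY}
Let $(X,\omega_0)$ be a compact K\"ahler manifold with $c_1(X)=0$, and let $f:X\to\Sigma$ be a holomorphic map with connected fibers onto a normal K\"ahler space $(\Sigma,\omega_\Sigma)$, with $0<\dim\Sigma<\dim X$. Near every canonical fiber, the Ricci-flat K\"ahler metrics in $[f^*\omega_\Sigma+\e\omega_0]$ converge in $C^\alpha$ as $\e\to0$, for some $\alpha>0$.
\end{thm}

We do not determine the optimal regularity between $C^\alpha$ and $C^{2n+2}$, and we do not address the Ricci curvature near singular fibers.

The proof uses no model for the metrics at the singular points. The main ingredient is a \emph{bounded} function whose Laplacian, at the scale of the fibers, is as large as we wish near the critical set of $f$. Adding it to a test function moves the maximum away from the critical set. We construct it in Section \ref{barrier-sect} by solving Monge-Amp\`ere equations on the images of local branched coverings. The use of an auxiliary Monge-Amp\`ere equation is in the spirit of Guo-Phong-Tong \cite{GPT}. In Section \ref{local-sect} the barrier is used twice: first to bound the metrics, and then to carry a convergence estimate with polynomial rate from the regular points of $f$ to the critical ones. For that estimate we combine Caffarelli's iteration \cite{Ca} on the base, the positivity theorem of Schumacher and P\u{a}un \cite{Sc,Pa}, and a sharp Schwarz lemma modeled on \cite{TWY}.

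\section{Preliminary}

We write $\omega_E$ for the Euclidean K\"ahler form, $B_r$ for the Euclidean ball of radius $r$ about the origin, and $\det v$ for the determinant of the complex Hessian of $v$. We abbreviate plurisubharmonic to psh. We first recall Ko{\l}odziej's estimates \cite{Ko}. For the dependence of the constant in (b), see \cite[Theorem A]{DGG}.

\begin{thm}\label{Kolodziej}
{\rm(a)} Let $\mathbb B\subset\C^N$ be a ball, $p>1$ and $0\leq\Theta\in L^p(\mathbb B)$. There is a continuous psh function $U$ on $\mathbb B$ with $\det U=\Theta$ in the pluripotential sense and $|U|\leq C(\mathbb B,p)\|\Theta\|_{L^p}^{1/N}$.

{\rm(b)} Let $(Y^n,\theta)$ be a compact K\"ahler manifold. Let $\nu$ be a probability measure such that $\int_Ye^{-a(v-\sup v)}d\nu\leq A$ for all $\theta$-psh functions $v$, where $a>0$. If $\theta+\ddb\vp$ is a K\"ahler metric whose normalized volume form is at most $A\nu$, then $\osc_Y\vp\leq C(n,a,A)$.
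\end{thm}

Next we need the local estimates of Sherman-Weinkove, with their polynomial dependence on the ellipticity. The different values of $\lambda$ below are related by rescaling.

\begin{thm}[\cite{SW}]\label{SW}
Let $\omega(t)$ solve $\partial_t\omega=-\Ric(\omega)-\lambda\omega$ on $B_1\times[-1,0]$, where $0\leq\lambda\leq1$, and suppose $\Lambda^{-1}\omega_E\leq\omega\leq\Lambda\omega_E$. Then on $B_{1/2}\times[-\frac14,0]$ the space-time derivatives of $\omega$ of order $k$ are bounded by $C_k\Lambda^{C_k}$, where $C_k$ depends only on $k$ and the dimension.
\end{thm}

On the base we will use two regularity theorems. Part (a) is due to Y.~Wang \cite{Wa}. Part (b) is Savin's small perturbation theorem \cite{Sa}, followed by the Schauder estimates.

\begin{thm}\label{regularity}
Let $0<\gamma<1$ and $\Lambda\geq1$.

{\rm(a)} Let $v$ be a continuous psh function on $B_1\subset\C^m$ with $\det v=G$. If $|v|+\Delta v+G^{-1}\leq\Lambda$ and $\|G\|_{C^\gamma}\leq\Lambda$, then $\|v\|_{C^{2,\gamma}(B_{1/2})}\leq C(m,\gamma,\Lambda)$.

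{\rm(b)} Let $P$ be a real quadratic polynomial with $\Lambda^{-1}\omega_E\leq\ddb P\leq\Lambda\omega_E$, and let $v$ be a smooth psh function on $B_1$ with $\det v=\det P$. If $\sup|v-P|$ is small enough in terms of $m$ and $\Lambda$, then $\|v-P\|_{C^3(B_{1/2})}\leq C(m,\Lambda)\sup|v-P|$.
\end{thm}

Finally, we recall the analytic meaning of canonical singularities. Let $f$ be a holomorphic map from an $N$-manifold with a smooth volume form $\Omega$ to $\C^m$. On the regular points of $f$ in $X_z=f^{-1}(z)$, define a measure $\mu_z$ by $\Omega=\mu_z\wedge f^*\omega_E^m$, and extend it by zero. Suppose that $X_z$ has pure dimension $n=N-m$ and that the critical points of $f$ are nowhere dense in it. Then $X_z$ is a reduced local complete intersection, and
\begin{equation}\label{canonical}
X_z\text{ is normal and canonical}\iff\mu_z\text{ is locally finite.}
\end{equation}
Indeed, $\mu_z$ is locally comparable to the squared modulus of a generator of the dualizing sheaf. It has finite mass exactly when this generator extends holomorphically to a resolution. In that case the conductor of the normalization is trivial.

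\section{Barrier functions near singular fibers}\label{barrier-sect}

From now until the proofs of the main theorems, we assume the following.

\medskip
\noindent$(\star)$ $(M,\omega_0)$ is a K\"ahler $N$-manifold with a smooth volume form $\Omega$, and $f:M\to B_4\subset\C^m$ is a proper surjective holomorphic map whose fibers are connected, normal and $n$-dimensional, with canonical singularities.
\medskip

Let $D\subset B_4$ be the set of critical values, a proper analytic subset. Set
\[
\chi=f^*\omega_E,\qquad H=\frac{\chi^m\wedge\omega_0^n}{\omega_0^N},\qquad F(z)=\mu_z(X_z),\qquad \V=\int_{X_z}\omega_0^n .
\]
Then $\{H=0\}$ is the critical set of $f$, the measure $\mu_z$ is comparable to $H^{-1}\omega_0^n|_{X_z}$, and $\V$ is a constant. This section is devoted to the following result.

\begin{thm}\label{barrier}
There is $\sigma>0$, and for each $A\geq1$ there is $C$, with the following property. For all $\e\in(0,1]$ and $K\geq1$ there is a smooth function $\U$ on $M$ with $0\leq\U\leq C$ such that
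\[
\e\,\Delta_\omega\U\geq\min\{H^{-\sigma},K\}-C
\]
at each point of $f^{-1}(B_3)$, for every K\"ahler metric $\omega$ which satisfies $\chi+\e\omega_0\leq A\omega$ and $\omega^N\leq A\e^n\Omega$ at that point.
\end{thm}

We first show that integrability on one fiber passes uniformly to its neighbors. Related results can be found in \cite{DK,AA,DGG}. The proof below adapts the induction of Pham Hoang Hiep \cite{Hi} to varying singular fibers.

\begin{lma}\label{integrability}
Let $f$ be a holomorphic map from an open subset of $\C^{m+n}$ to $\C^m$, and define $\mu_z$ using Lebesgue measure. Suppose that $X_0$ has pure dimension $n$. Let $W=\prod|g_i|^{-2\delta_i}$ be a finite product with $g_i$ holomorphic and $\delta_i\geq0$. Suppose that the critical points of $f$ and the zeros of the $g_i$ are nowhere dense in $X_0$. If $W\mu_0$ is locally finite, then $W\mu_z\to W\mu_0$ weakly as $z\to0$ through regular values.
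\end{lma}

\begin{proof}
We use induction on $n$, for all $m$ at once. The case $n=0$ is clear. The assertion is local near a point of $X_0$, which we take to be the origin. Choose linear coordinates so that $\pi=(f,x')$ is finite at the origin, where $x'=(x_1,\dots,x_n)$. Take small neighborhoods $V\Subset V^+$ of the origin which $\pi$ maps finitely and properly onto polydiscs. After scaling, $x'$ ranges over the unit polydisc $\mathbb D^n$ on $V$. Let $J$ be the Jacobian of $\pi$, so that $\mu_z$ is a constant multiple of $|J|^{-2}|dx'|^2$. The zeros of $g=J\prod g_i$ are nowhere dense in $X_0\cap V^+$.

We claim that $W\mu_z$ has bounded mass on a fixed neighborhood of the origin, for small regular values $z$. Let $X_{z,a}$ and $\mu_{z,a}$ be the fibers and fiber measures of $(f,x_1)$ on $V^+$. By Fubini's theorem, $I(a)=\int W\,d\mu_{0,a}$ is integrable in $a$, while $|a|^{-2}$ is not. Hence for any $\tau>0$ there are arbitrarily small $a\neq0$ such that $I(a)<\tau^2|a|^{-2}$ and the zeros of $g$ are nowhere dense in $X_{0,a}$. By the inductive hypothesis,
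\[
\int_{V}W\,d\mu_{z,b}\leq\tau^2|a|^{-2}
\]
for all regular values $(z,b)$ close to $(0,a)$. For each small regular value $z$, Sard's theorem provides such a $b$ with $|b-a|\leq|a|$. The manifold $X_z\cap V$ is Stein. The Ohsawa-Takegoshi theorem for top-degree forms \cite{OT}, whose constant is universal, gives a holomorphic function $\Phi$ on it with
\[
\Phi=1\ \text{ on }\{x_1=b\},\qquad\int_V|\Phi|^2W\,d\mu_z\leq C\tau^2|a|^{-2}.
\]
The function $(\Phi-1)/(x_1-b)$ is holomorphic. Let $q(x')$ be the sum of its squared modulus over the sheets of $X_z\cap V\to\mathbb D^n$. Then $q$ is psh. Since $W\mu_z\geq c|dx'|^2$, the integral of $q$ over $\{|x_1|>\frac34\}$ is at most $C(1+\tau^2|a|^{-2})$. By the sub-mean value inequality, $q$ obeys the same bound pointwise on $\frac12\mathbb D^n$. Therefore
\[
|\Phi-1|\leq C(|a|+\tau)\quad\text{where }x'\in\tfrac12\mathbb D^n\text{ and }|x_1|<|a|,
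\]
with $C$ independent of $\tau,a,z$. Fix $\tau$ and $a$ so that the right side is at most $\frac12$. The $W\mu_z$-mass of this region is then at most $C\tau^2|a|^{-2}$, which proves the claim.

On a log resolution of $X_0$, the local finiteness of $W\mu_0$ amounts to finitely many strict inequalities. Hence $|g|^{-2\delta}W\mu_0$ is finite near the origin for some $\delta>0$. By the claim for this weight, the $W\mu_z$-mass of $\{|g|<s\}$ near the origin is at most $Cs^{2\delta}$. Weak convergence is clear on $\{g\neq0\}$, and the lemma follows.
\end{proof}

In particular, for a proper map the fibers near a canonical one are again canonical. This follows from the lemma with $W=1$, Fatou's lemma, the semicontinuity of fiber dimensions and \eqref{canonical}.

We return to $(\star)$. Cover $f^{-1}(\overline B_3)$ by finitely many open sets $V'\Subset V$, where each $V$ lies in a coordinate chart and carries a finite proper map $\pi=(f,x')$ onto a polydisc, with Jacobian $J$ as above. By \eqref{canonical}, Lemma \ref{integrability} and the last paragraph of its proof, we can arrange that
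\begin{equation}\label{J}
\int_V|J|^{-2\delta}d\mu_z\leq C\qquad\text{for all }z\notin D,
\end{equation}
for some $\delta>0$. Since $|J|^2\leq CH$, it follows that
\begin{equation}\label{F}
\int_{X_z}H^{-\delta}d\mu_z\leq C,\qquad C^{-1}\leq F(z)\leq C,\qquad|F(z)-F(z')|\leq C|z-z'|^\gamma
\end{equation}
for $z,z'\in\overline B_3\setminus D$ and some $\gamma>0$. For the last inequality, insert a cutoff function of $H/s$ into the integral defining $F$. This changes $F$ by at most $Cs^\delta$. Differentiating along horizontal lifts shows that the new integral has gradient at most $Cs^{-C}$. Now take $s$ to be a small power of $|z-z'|$.

We also record a uniform Skoda inequality. For families over a disc, see \cite{DGG}.

\begin{lma}\label{Skoda}
There are $a,C>0$ such that $\int_{X_z}e^{-av}d\mu_z\leq C$ for all $z\in\overline B_3\setminus D$ and all $\omega_0$-psh functions $v$ on $X_z$ with $\sup v=0$.
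\end{lma}

\begin{proof}
It suffices to treat $z$ near a given $y\in\overline B_3$, using the charts for which $\overline{V'}$ meets $X_y$. In each of them choose a bounded potential $p_V\leq0$ for $\omega_0$. Let $v^{\rm sum}$ and $v^{\max}$ be the sum and the maximum of $v+p_V$ over the sheets of $X_z\cap V\to\mathbb D^n$. Both are nonpositive psh functions on $\mathbb D^n$. Fix a small ball $O\Subset\mathbb D^n$ such that $J\neq0$ on $\pi^{-1}(\{y\}\times\overline O)$.

We claim that $v^{\rm sum}$ is uniformly bounded in $L^1_{\rm loc}(\mathbb D^n)$ for $z$ near $y$. Consider any sequence $z_j\to y$ with functions $v_j$. Near the regular locus of $X_y$, the map $f$ is locally a product, and this locus is connected because $X_y$ is connected and normal. After passing to a subsequence, the $v_j$ therefore either are bounded in $L^1$ near each point of this locus, or tend to $-\infty$ uniformly near each such point. In the second case $v_j^{\max}\to-\infty$ on $O$, and hence locally uniformly on $\mathbb D^n$, in every chart. This contradicts $\sup v_j=0$. In the first case $v_j^{\rm sum}$ is bounded in $L^1(O)$, and hence in $L^1_{\rm loc}(\mathbb D^n)$. This proves the claim.

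By the usual Skoda inequality, $e^{-a_0v^{\rm sum}}$ is uniformly integrable on $x'(V')$ for some $a_0>0$. We have $v\geq v^{\rm sum}\circ x'$, and the sum of $|J|^{-2}$ over the sheets is bounded in $L^{1+\delta}$ by \eqref{J}. H\"older's inequality completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{barrier}]
Choose $p>1$ and $\sigma>0$ with $p(1+N\sigma)\leq1+\delta$, and put $k=\min\{H^{-\sigma},K\}$. Fix a chart $V$ and a point $z_0\in\overline B_3$, and let $\zeta=\e^{-1/2}(f-z_0)$. For $|\zeta|<3$ and $x'\in\mathbb D^n$ define
\[
\Theta(\zeta,x')=\sum_{x\in V,\ \pi(x)=(z_0+\sqrt\e\zeta,\,x')}|J(x)|^{-2-2N\sigma},
\]
and extend $\Theta$ by zero to a fixed ball in $\C^N$. The number of sheets is bounded, so \eqref{J} gives $\|\Theta\|_{L^p}\leq C$ independently of $\e$ and $z_0$. Let $U$ be given by Theorem \ref{Kolodziej}(a), and pull it back to $V\cap\{|\zeta|<3\}$ by $(\zeta,x')$. In the coordinates of the chart,
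\[
|U|\leq C,\qquad\det U\geq\e^{-m}|J|^2\Theta\geq\e^{-m}|J|^{-2N\sigma}\geq c\,\e^{-m}k^N.
\]
The function $k$ is positive and continuous. By the concavity of $\det^{1/N}$, a sufficiently fine mollification of $U$ satisfies the same bounds, with a smaller $c$, on any given compact subset (see \cite{GLZ}). So we may assume that $U$ is smooth. Since $\omega^N\leq A\e^n\Omega$, the arithmetic-geometric mean inequality gives $\e\Delta_\omega U\geq ck$.

Let $\eta=\eta_1(x)^2\eta_2(\zeta)^2$ be a cutoff function which is supported in $V\cap\{|\zeta|<2\}$ and equals $1$ on $V'\cap\{|\zeta|\leq1\}$. Since $\chi+\e\omega_0\leq A\omega$, we have $|\Delta_\omega\eta|+|\nabla\eta|^2/\eta\leq C/\e$. Hence
\begin{align*}
\e\Delta_\omega(\eta e^U)&=\e e^U\big(\eta\Delta_\omega U+\eta|\nabla U|^2+2\operatorname{Re}\langle\nabla\eta,\nabla U\rangle+\Delta_\omega\eta\big)\\
&\geq\e e^U\big(\eta\Delta_\omega U-|\nabla\eta|^2/\eta+\Delta_\omega\eta\big)\geq c\,\eta k-C.
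\end{align*}
Sum the functions $\eta e^U$ over all charts and over a maximal $\sqrt\e$-separated set of points $z_0$. Their supports have bounded overlap, and the sets $\{\eta=1\}$ cover $f^{-1}(B_3)$. A fixed multiple of the sum is the required function.
\end{proof}

\section{Local estimates across singular fibers}\label{local-sect}

Assume $(\star)$ and $\Ric(\Omega)=0$. Let $\lambda\in\{0,1\}$ and $\e\in(0,1]$. We consider smooth K\"ahler metrics on $M\times[-4,0]$ of the form
\begin{equation}\label{MA}
\omega(t)=\e e^{-\lambda t}\omega_0+\ddb\vp,\qquad\omega^N=(\e e^{-\lambda t})^ne^u\,\Omega,\qquad u=\dot\vp+\lambda\vp,
\end{equation}
which satisfy
\begin{equation}\label{apriori}
|\vp|+|\dot\vp|+|\ddot\vp|+\tr_\omega\chi\leq A.
\end{equation}
Then $\partial_t\omega=-\Ric(\omega)-\lambda\omega$. The main result of this section is the following.

\begin{thm}\label{local}
There are $\alpha\in(0,1)$ and $C$, depending only on $A$ and the data in $(\star)$, such that $\|\omega(0)\|_{C^\alpha(f^{-1}(B_1))}\leq C$.
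\end{thm}

We write $\Box=\partial_t-\Delta_{\omega(t)}$ and $Q_s=f^{-1}(\overline B_s)\times[-s,0]$, and we do not distinguish functions and forms on the base from their pull-backs. The positive constants $C,c,\gamma$ are independent of $\e$ and may change from line to line. Theorem \ref{local} is a consequence of the next two propositions.

\begin{prop}\label{C11}
On $Q_2$ we have $\osc_{X_z}\vp\leq C\e$ for every fiber, and
\begin{equation}\label{bounds}
C^{-1}(\chi+\e\omega_0)\leq\omega\leq CH^{-1}(\chi+\e\omega_0),\qquad\omega\leq C\omega_0 .
\end{equation}
\end{prop}

\begin{prop}\label{approx}
If $\e$ is small, there are constant K\"ahler forms $\beta_z$ on $\C^m$, for $z\in B_{3/2}$, such that
\[
|\beta_z|\leq C,\qquad|\beta_z-\beta_{z'}|\leq C(|z-z'|+\e)^\gamma,\qquad\sup_{X_z}|\omega(0)-f^*\beta_z|_{\omega_0}\leq C\e^\gamma .
\]
\end{prop}

\begin{proof}[Proof of Theorem \ref{local}]
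By \eqref{bounds}, $C^{-1}\e\omega_0\leq\omega\leq C\omega_0$. In fixed charts, Theorem \ref{SW} then bounds the first derivatives of $\omega(0)$ by $C\e^{-L}$ for some $L\geq1$. In particular we may assume that $\e$ is small. Consider two points at distance $d\leq1$. If $d\leq\e^{2L}$, the values of $\omega(0)$ at these points differ by at most $Cd^{1/2}$. Otherwise, by Proposition \ref{approx}, they differ by at most $C(d+\e)^\gamma\leq Cd^{\gamma/(2L)}$.
\end{proof}

The first two steps of the next proof follow \cite{ST07,To,FZ,Li21}. The barrier enters in the third.

\begin{proof}[Proof of Proposition \ref{C11}]
{\bf Step 1.} By \eqref{apriori}, $\omega^n\wedge\chi^m\leq C\omega^N\leq C\e^n\Omega$, so $(\omega|_{X_z})^n\leq C\e^n\mu_z$. Lemma \ref{Skoda} and Theorem \ref{Kolodziej}(b) give $\osc_{X_z}\vp\leq C\e$ for $z\in\overline B_3\setminus D$. Since $f$ is open, this extends to the singular fibers over $B_3$.

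Let $\uvp=\V^{-1}f_*(\vp\,\omega_0^n)$, which is smooth off $D$. The form $f_*(\omega_0^{n+1})$ is nonnegative and its trace is at most $CF\leq C$. Hence
\begin{equation}\label{average}
\ddb\uvp=\V^{-1}f_*(\omega\wedge\omega_0^n)+O(\e)\geq-C\e\,\omega_E\quad\text{on }B_3\setminus D.
\end{equation}

{\bf Step 2.} Fix a holomorphic function $h\not\equiv0$ on $B_4$ which vanishes on $D$ and has $|h|\leq1$ on $B_3$. Let $\eta_s=(s^2-|z|^2)(s+t)$. Since $\tr_\omega\chi\leq A$, we have $\Box\log\eta_s\leq C\eta_s^{-2}$. The parabolic Schwarz lemma gives $\Box\log\tr_\omega\omega_0\leq C_0\tr_\omega\omega_0+1$. For $\kappa>0$ put
\[
\Phi=\log(\e\eta_3^2\tr_\omega\omega_0)-(C_0+1)\frac{\vp-\uvp}{\e}+\kappa\log|h|^2 .
\]
This function attains its maximum on $Q_3$ at a point where $h\eta_3\neq0$. Using $\Delta\vp\leq N-\e\tr_\omega\omega_0$ and \eqref{average}, we find at this point
\[
0\leq\Box\Phi\leq-\tr_\omega\omega_0+C\e^{-1}+C\eta_3^{-2}.
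\]
By Step 1, $\Phi\leq C$. Letting $\kappa\to0$ gives $\chi+\e\omega_0\leq C\omega$ on $Q_{5/2}$. Since $\omega^N\leq CH^{-1}(\chi+\e\omega_0)^N$, the second inequality in \eqref{bounds} also holds on $Q_{5/2}$.

{\bf Step 3.} Let $\eta=\eta_{5/2}$ and $L=\max_{Q_{5/2}}\eta^{2/\sigma}\tr_{\omega_0}\omega$. With $\U$ from Theorem \ref{barrier}, consider
\[
\Phi=\log\big(\eta^{2/\sigma}\tr_{\omega_0}\omega\big)+\U .
\]
At a maximum point of $\Phi$ we have $\eta^{2/\sigma}\tr_{\omega_0}\omega\geq C^{-1}L$. So $\eta$ is bounded below there by a positive number which may depend on the solution, but not on $K$. By the Aubin-Yau inequality and Step 2, $\Box\log\tr_{\omega_0}\omega\leq C\tr_\omega\omega_0\leq C/\e$. Thus at the maximum point
\[
0\leq\e\Box\Phi\leq C\eta^{-2}-\min\{H^{-\sigma},K\}.
\]
If $K$ is large enough, this forces $H^{-1}\leq C\eta^{-2/\sigma}$. By Step 2, $\tr_{\omega_0}\omega\leq CH^{-1}$. Hence $\eta^{2/\sigma}\tr_{\omega_0}\omega\leq C$ at this point, and $L\leq C$.
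\end{proof}

\begin{proof}[Proof of Proposition \ref{approx}]
By \eqref{bounds} and \eqref{average}, $C^{-1}\omega_E\leq\ddb\uvp\leq C\omega_E$ on $B_2\setminus D$ for $t\in[-2,0]$, when $\e$ is small. Since $\uvp$ is bounded, it extends across $D$ with the same inequalities. In particular it is uniformly bounded in $C^{1,1/2}$ on smaller balls. Thus
\[
|\vp(x,t)-\vp(x',t)|\leq C(|f(x)-f(x')|+\e).
\]
Interpolating in time with $|\ddot\vp|\leq A$, we obtain
\begin{equation}\label{u}
|u(x,t)-u(x',t')|\leq C(|f(x)-f(x')|+\e)^{1/2}+C|t-t'|,
\end{equation}
and the same estimate for $\dot\vp$.

Put $c_0=\binom Nm\V$. At time $0$, let $\psi$ and $G$ be the mollifications at scale $\e$ of $\uvp$ and of $z\mapsto c_0^{-1}\int_{X_z}e^ud\mu_z$. By \eqref{F} and \eqref{u}, over $B_{7/4}$ we have
\[
|\vp(0)-\psi|\leq C\e,\quad C^{-1}\omega_E\leq\ddb\psi\leq C\omega_E,\quad G\geq c,\quad\|G\|_{C^\gamma}\leq C.
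\]
For $z_0\in B_{3/2}$ define
\[
E(r)=\min_P\ r^{-2}\sup_{B_r(z_0)}|\psi-P|,
\]
where $P$ ranges over the real quadratic polynomials with $\det P=G(z_0)$.

\medskip
\noindent{\bf Claim 1.} There is $r_0>0$ such that $E(r)\leq Cr^\gamma$ for $\e^{1/4}\leq r\leq r_0$.

\begin{proof}[Proof of Claim 1]
We work at time $0$. Let $\omega'=\ddb\psi+\e\omega_0$, so that $0<\omega'\leq C\omega$. Then $\omega^N-\omega'^N=\ddb((\vp-\psi)T)$, where $T=\sum_j\omega^j\wedge\omega'^{N-1-j}$ is positive and $\chi\wedge T\leq C\e^n\Omega$. Also $f_*(\omega'^N)=c_0\e^n(\det\psi+O(\e))\omega_E^m$. Integrating by parts and using $F\leq C$, we get
\begin{equation}\label{weak}
\Big|\int\xi\,(\det\psi-G)\Big|\leq C\int\big(\e|\ddb\xi|+\e^\gamma|\xi|\big)\quad\text{for all }\xi\in C_c^\infty(B_{7/4}).
\end{equation}

We will find $\delta_0,\theta\in(0,\frac14)$ such that, for small $r\geq\e^{1/4}$,
\begin{equation}\label{iteration}
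E(r)\leq\delta_0\quad\Longrightarrow\quad E(\theta r)\leq\theta^{1/2}E(r)+Cr^\gamma .
\end{equation}
Let $P$ realize $E(r)$. Then $\ddb P$ is within $C\delta_0$ of an average of $\ddb\psi$, so it is uniformly equivalent to $\omega_E$. Subtract the pluriharmonic part of $P$ at $z_0$ from both $\psi$ and $P$, rescale $B_r(z_0)$ to $B_1$, and divide by $r^2$. Call the results $\psi_r$ and $P_r$. The function $\psi_r$ is bounded with bounded Laplacian, so it is uniformly Lipschitz on $B_{3/4}$. Let $v$ be the psh solution of
\[
\det v=G(z_0)\ \text{ in }B_{1/2},\qquad v=\psi_r\ \text{ on }\partial B_{1/2}.
\]
It is smooth \cite{CKNS} and uniformly bounded in $C^{1/2}(\overline B_{1/2})$ \cite{BT}.

Let $w=\pm(\psi_r-v)$ and $0<s<1$. Put $\xi=\vartheta(w)$, where $\vartheta$ is smooth and convex, vanishes on $(-\infty,s]$, and has slope $1$ on $[2s,\infty)$. The support of $\xi$ has distance at least $cs^2$ from $\partial B_{1/2}$. Since $\ddb\xi\geq-\ddb(\psi_r+v)$ and $\int\Delta\xi=0$,
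\[
\int|\ddb\xi|\leq C\int_{\operatorname{supp}\xi}\Delta(\psi_r+v)\leq Cs^{-4}.
\]
Integrate by parts, using $\ddb\psi_r\geq c\,\omega_E$ and $\ddb v\geq0$, and apply the rescaled form of \eqref{weak}. This gives
\[
c\int_{\{w>2s\}}|\nabla w|^2\leq\Big|\int\xi\,(\det\psi_r-\det v)\Big|\leq C(\e r^{-2}s^{-4}+r^\gamma).
\]
Here $\e r^{-2}\leq r^2$. Take $s=r^{1/4}$. The Poincar\'e inequality for $(w-2s)_+$ and the H\"older bound for $w$ now yield $|\psi_r-v|\leq Cr^\gamma$. By Theorem \ref{regularity}(b), $\|v-P_r\|_{C^3(B_{1/4})}\leq C(E(r)+r^\gamma)$. The second-order Taylor polynomial of $v$ at the origin has determinant $G(z_0)$. Hence
\[
E(\theta r)\leq C\theta(E(r)+r^\gamma)+C\theta^{-2}r^\gamma,
\]
which proves \eqref{iteration} for a suitable $\theta$.

To start the iteration, consider any sequence of solutions with $\e\to0$. Along a subsequence, $\psi$ and $G$ converge uniformly, and by \eqref{weak} the limits satisfy $\det\psi_\infty=G_\infty$. Theorem \ref{regularity}(a) bounds $\psi_\infty$ locally in $C^{2,\gamma}$, independently of the sequence. So for each sufficiently small fixed $r_0$ we have $E(r_0)\leq\delta_0$ for all $z_0$, once $\e$ is small. Iterating \eqref{iteration} proves the claim.
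\end{proof}

From now on let $r=\e^{1/4}$, let $P$ realize $E(r)$, and set $\beta=\beta_{z_0}=\ddb P$. This form is uniformly equivalent to $\omega_E$. By Claim 1, the optimal polynomials on two nested balls of radii comparable to $s\geq r$ have Hessians differing by at most $Cs^\gamma$. Summing over dyadic scales gives $|\beta_z-\beta_{z'}|\leq C(|z-z'|+\e)^\gamma$.

It remains to compare $\omega$ with $\beta$. Let $Z_s=f^{-1}(\overline B_s(z_0))\times[-s^2,0]$. By \eqref{F} and \eqref{u},
\begin{equation}\label{G}
c_0G(z_0)=(1+O(\e^\gamma))\,e^uF\quad\text{on }Z_r,\text{ off }f^{-1}(D).
\end{equation}

\medskip
\noindent{\bf Claim 2.} $\beta\leq(1+C\e^\gamma)\,\omega$ on $Z_{r/2}$.

\begin{proof}[Proof of Claim 2]
On each smooth fiber, solve the Aubin-Yau equation
\[
(\omega_0+\ddb\rho)^n=e^{r\rho}\mu_z .
\]
The function $\rho$ is smooth on $f^{-1}(B_3\setminus D)$. The potential of the K\"ahler metric in $[\omega_0|_{X_z}]$ with volume form $\V\mu_z/F$ has bounded oscillation, by Lemma \ref{Skoda} and Theorem \ref{Kolodziej}(b). Comparing $\rho$ with it by the maximum principle gives $|\rho-r^{-1}\log(\V/F)|\leq C$. Thus
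\begin{equation}\label{rho}
e^{r\rho}=(1+O(r))\V/F,\qquad\e|\rho|\leq Cr^3 .
\end{equation}

The form $\omega_\rho=\omega_0+\ddb\rho$ is nonnegative on the total space $f^{-1}(B_3\setminus D)$, by the argument of \cite{Sc,Pa}. Indeed, since $\Ric(\Omega)=0$, the metric which it induces on the relative canonical bundle has curvature $r(\omega_\rho-\omega_0)$. If $Y$ is the $\omega_\rho$-horizontal lift of a constant vector field on the base, Schumacher's identity on a fiber therefore reads
\[
(r-\Delta_{\omega_\rho|_{X_z}})\,\omega_\rho(Y,\bar Y)=|\bar\partial Y|^2+r\,\omega_0(Y,\bar Y)\geq0 .
\]
Hence $\omega_\rho(Y,\bar Y)\geq0$. It follows from this, \eqref{G} and \eqref{rho} that $\omega'=\beta+\e\omega_\rho$ satisfies
\begin{equation}\label{sub}
\omega'\geq\beta,\qquad\omega'^N\geq\tbinom Nm\e^n\beta^m\wedge\omega_\rho^n\geq(1-C\e^\gamma)\,\omega^N
\end{equation}
on $Z_r$, off $f^{-1}(D)$.

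Fix $x_0\in X_{z_0}$ and put $v=\vp-P-t\dot\vp(x_0,0)-\e\rho$. By Claim 1, \eqref{rho} and the estimate \eqref{u} for $\dot\vp$, we have
\begin{equation}\label{v}
|v|\leq C\e^\gamma r^2,\qquad\Box v\geq\tr_\omega\omega'-N-C\e^\gamma .
\end{equation}
Fix $\gamma$ such that \eqref{sub} and \eqref{v} hold, and let $\tau=\e^{\gamma/2}$. Let $\ell$ be a linear function on $\C^m$ with $|\partial\ell|_\beta=1$, and let $w=|\partial(\ell\circ f)|_\omega^2$. Then $w\leq C$ and $\Box w\leq\lambda w$. Choose a function $\Theta(z,t)\geq0$ which vanishes on $Z_{r/2}$, is at least $\sup w$ on the parabolic boundary of $Z_r$, and has $|\Box\Theta|\leq Cr^{-2}$. Consider a maximum point in $Z_r$ of
\[
\Phi=\tau(w-\Theta)-r^{-2}v+\kappa\log|h|^2,\qquad\kappa>0.
\]
It lies on a smooth fiber. If it lies on the parabolic boundary, then $\Phi\leq C\tau^2$. Otherwise $\Box\Phi\geq0$ there, and \eqref{v} gives $\tr_\omega\omega'\leq N+C\tau$. By \eqref{sub}, the eigenvalues of $\omega'$ with respect to $\omega$ then nearly give equality in the arithmetic-geometric mean inequality, so they all equal $1+O(\sqrt\tau)$. In particular $\beta\leq(1+C\sqrt\tau)\omega$, and so $w\leq1+C\sqrt\tau$, at this point.

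In both cases $\Phi\leq\tau(1+C\sqrt\tau)$ on $Z_r$. Letting $\kappa\to0$, we get $w\leq1+C\sqrt\tau$ on $Z_{r/2}$. Since $\ell$ is arbitrary, the claim follows.
\end{proof}

\medskip
\noindent{\bf Claim 3.} $|\omega-\beta|_{\omega_0}\leq C\e^\gamma H^{-C}$ on $Z_{\sqrt\e}$.

\begin{proof}[Proof of Claim 3]
After a bounded linear change of the coordinates $z_1,\dots,z_m$, we may regard $\beta$ as Euclidean. Let $a_1,\dots,a_m$ be the eigenvalues of the matrix $\langle\partial z_a,\partial z_b\rangle_\omega$. Then $\binom Nm\beta^m\wedge\omega^n=a_1\cdots a_m\,\omega^N$. Integrate this over a smooth fiber in $Z_{r/2}$. By \eqref{G}, the average of $a_1\cdots a_m$ with respect to $e^u\mu_z$ is $1+O(\e^\gamma)$. By Claim 2, $0\leq a_i\leq1+C\e^\gamma$. Hence
\begin{equation}\label{L1}
\int_{X_z}\sum_i|a_i-1|\,d\mu_z\leq C\e^\gamma .
\end{equation}

Let $(x_1,t_1)\in Z_{\sqrt\e}$ and $s=\min\{H(x_1),1\}$. Since $\omega\leq C\omega_0$, we may assume $s\geq\e^{1/4}$. From a fixed chart, select $n$ coordinates $y=(y_k)$, centered at $x_1$, such that the Jacobian of $(z,y)$ at $x_1$ is at least $c\sqrt s$ in modulus. By the inverse function theorem, $(z,y)$ are coordinates on a polydisc of radius $cs$, on which $H\geq cs$. Put $\zeta=\e^{-1/2}(z-z(x_1))$ and consider the rescaled flow $\tilde\omega(t)=\e^{-1}\omega(t_1+\e t)$ on
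\[
|\zeta|\leq\e^{-1/8},\qquad|y|\leq cs,\qquad-1\leq t\leq0.
\]
This region corresponds to a subset of $Z_{r/2}$. By \eqref{bounds}, the metric $\tilde g$ is equivalent there to the Euclidean metric in $(\zeta,y)$, with constant $Cs^{-2}$. By Theorem \ref{SW}, its derivatives of order $k$ are bounded by $C_ks^{-C_k}$ on a region of half the size.

Call a quantity \emph{small} if it is bounded by $C\e^\gamma s^{-C}$. We use the indices $a,b$ for $\zeta$ and $k,l$ for $y$. By \eqref{L1} and interpolation, $\tilde g^{b\bar a}-\delta_{ab}$ is small, together with its space-time derivatives of order at most two. The Bochner formula
\[
(\partial_t-\Delta_{\tilde g})|\partial\zeta_a|^2=\lambda\e|\partial\zeta_a|^2-|\nabla\partial\zeta_a|^2
\]
then shows that $\nabla\partial\zeta_a$ is small. Equivalently, $\bar\partial$ of the vector field dual to $d\bar\zeta_a$ is small. Fix $a$, and let $Y^k=\tilde g^{k\bar a}$ be the vertical components of this vector field. Thus $\bar\partial Y^k$ is small, and so is $\tilde g_{a\bar l}+Y^k\tilde g_{k\bar l}$.

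We show that $Y$ itself is small at the origin at time $0$. Let
\[
\Psi=\e^{-1}\big(\vp(z,y,t_1)-\vp(z,0,t_1)\big).
\]
By Proposition \ref{C11}, $|\Psi|\leq C$ and the Laplacian of $\Psi$ in $y$ is bounded by $Cs^{-C}$. So $|\Psi_{\bar l}|\leq Cs^{-C}$. Moreover $\tilde g_{a\bar l}-\Psi_{a\bar l}=O(\sqrt\e s^{-C})$ is small.

Now restrict to the $\zeta_a$-axis. There $|Y|\leq\Lambda$ and $|\bar\partial Y|\leq\Lambda\e^\gamma$, with $\Lambda=Cs^{-C}$ and $\gamma<\frac14$. Let $R=\e^{-\gamma/4}$. By the Cauchy-Pompeiu formula, on the disc of radius $R^2$ the function $Y$ is within $C\Lambda R^{-2}$ of a holomorphic function. By the Cauchy estimates, $|Y-Y(0)|\leq C\Lambda/R$ on the disc of radius $R$. Consequently
\[
\frac{\partial}{\partial\zeta_a}\Big(\overline{Y^l(0)}\,\Psi_{\bar l}\Big)+\tilde g_{k\bar l}\,Y^k(0)\overline{Y^l(0)}
\]
is small on that disc. By Stokes' theorem, the average of the first term over the disc is at most $Cs^{-C}/R$ in modulus. The second term is at least $cs^2|Y(0)|^2$. Hence $Y(0)$ is small.

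It follows that $\tilde g_{a\bar l}$, and then $\tilde g_{a\bar b}-\delta_{ab}$, are small at the origin. In the coframe $(dz,dy)$, which is bounded with respect to $\omega_0$, the components of $\omega-\beta$ are $\tilde g_{a\bar b}-\delta_{ab}$, $\sqrt\e\,\tilde g_{a\bar l}$ and $\e\tilde g_{k\bar l}$. All of them are small.
\end{proof}

We finish the proof by using the barrier once more. Let $p\in X_{z_0}$, and let $Y$ be a constant unit vector field in a fixed chart around $p$. Since $Y$ is holomorphic, $w=|Y|^2_{\omega(t)}$ satisfies $\Box w=-|\nabla Y|^2-\lambda w\leq0$. Also $w\leq C_1$ by \eqref{bounds}. For small $\tau>0$ put
\[
\Theta=\frac{|x-p|^2}{\tau^2}+\frac{|f-z_0|^2-t}{\e},\qquad\Phi=w+\tau\U-C_1\Theta .
\]
By \eqref{bounds}, $\e|\Box\Theta|\leq C\tau^{-2}$. Consider a maximum point of $\Phi$ on the set $\{\Theta\leq1,\ t\leq0\}\subset Z_{\sqrt\e}$. If $\Theta=1$ there, then $\Phi\leq C\tau$. Otherwise
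\[
0\leq\e\Box\Phi\leq C\tau^{-2}-\tau\min\{H^{-\sigma},K\}.
\]
For $K$ large this gives $H\geq c\tau^{3/\sigma}$ at the maximum point, where we can then apply Claim 3. This point is within distance $\tau$ of $p$. In both cases we conclude that
\[
w(p,0)\leq\max\Phi\leq|Y|_\beta^2(p)+C\tau+C\e^\gamma\tau^{-C}.
\]
Taking $\tau$ to be a small power of $\e$, we obtain $\omega(0)\leq\beta+C\e^\gamma\omega_0$ at $p$. The opposite inequality $\beta\leq\omega(0)+C\e^\gamma\omega_0$ follows from Claim 2 and \eqref{bounds}.
\end{proof}

We can now prove the results stated in the introduction.

\begin{proof}[Proof of Theorem \ref{main}]
Let $\omega_\Sigma$ be a K\"ahler form on $\Sigma$ and $\Omega_X$ a volume form on $X$ with $\Ric(\Omega_X)=-f^*\omega_\Sigma$. The flow \eqref{NKRF} can be written as
\[
\omega(t)=e^{-t}\omega_0+(1-e^{-t})f^*\omega_\Sigma+\ddb\phi,\qquad\omega^N=e^{-nt}e^{\dot\phi+\phi}\,\Omega_X .
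\]
By Song-Tian \cite{ST16}, $\phi$, $\dot\phi$, $\tr_\omega f^*\omega_\Sigma$ and the scalar curvature $R$ are uniformly bounded on $X$. So is $\ddot\phi=-\dot\phi-R-m$. By \cite{ST12}, $\omega_\can=\omega_\Sigma+\ddb\phi_\can$ with $\phi_\can$ bounded, and
\begin{equation}\label{can}
c_0\,\omega_\can^m=e^{\phi_\can}f_*\Omega_X\quad\text{on }\Sigma\setminus S.
\end{equation}

Condition $(\star)$ holds over a small coordinate ball around $y$, on which we write $\omega_\Sigma=\ddb v$. Put $\vp=\phi+(1-e^{-t})v$ and $\Omega=e^{-v}\Omega_X$. For each $t_0\geq4$, after translating $t_0$ to $0$, we have \eqref{MA} and \eqref{apriori} with $\lambda=1$ and $\e=e^{-t_0}$. By Theorem \ref{local}, $\omega(t)$ is uniformly bounded in $C^\alpha$ near $X_y$. Since it converges weakly to $f^*\omega_\can$, it converges in $C^\alpha$ after decreasing $\alpha$. Pulling back by a local section through a regular point of $X_y$ shows that $\omega_\can$ is $C^\alpha$. It is positive because $\omega(t)\geq cf^*\omega_\Sigma$.

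Suppose now that all fibers are canonical, so that $\Sigma$ is smooth. Let $\underline\phi$ be the fiber average of $\phi$. For $t\in[j,j+1]$, let $\psi_j(t)$ be obtained by mollifying $\underline\phi(t)$ at scale $e^{-j/4}$ in finitely many charts and patching with a partition of unity. Since $\underline\phi$ is bounded in $C^{1,1/2}$, Claim 1 shows that $\omega_\Sigma+\ddb\psi_j$ differs from $\beta_z$ by $O(e^{-\gamma j})$ at each point $z$. By \eqref{u}, $\dot\psi_j+\psi_j=\dot\phi+\phi+O(e^{-\gamma j})$. Hence, by \eqref{G},
\[
\dot\psi_j+\psi_j=\log\frac{c_0(\omega_\Sigma+\ddb\psi_j)^m}{f_*\Omega_X}+O(e^{-\gamma j}).
\]
The function $\phi_\can$ is $C^{2,\alpha}$ and solves \eqref{can} on all of $\Sigma$. Apply the maximum principle to $\psi_j-\phi_\can$ on $\Sigma\times[j,j+1]$. Since $\phi-\psi_j=O(e^{-\gamma j})$, the numbers $d_j=\sup_X|\phi(j)-\phi_\can|$ satisfy $d_{j+1}\leq e^{-1}d_j+Ce^{-\gamma j}$, and $|\phi-\phi_\can|\leq Ce^{-\gamma t}$ for all $t$. By Theorem \ref{local} and the Schauder estimates, $\phi-\phi_\can$ is bounded in $C^{2,\alpha}(X)$. Interpolation gives the exponential convergence, with a smaller $\alpha$.
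\end{proof}

\begin{proof}[Proof of Theorem \ref{converse}]
By Theorem \ref{main}, (i) implies (ii), and clearly (ii) implies (iii). Assume (iii), and let $s$ be the section. The image of the holomorphic retraction $s\circ f$ is a submanifold, so $\Sigma$ is smooth near $y$. We use coordinates $z$ centered at $y$. By weak convergence, $f^*\omega_\can\leq C\omega_0$ off $f^{-1}(S)$. Pulling back by $s$ gives $\omega_\can\leq C\omega_E$. By \eqref{can}, $F\leq C$ off $S$, and therefore
\[
\operatorname{Vol}\{|f|<r\}\leq Cr^{2m}.
\]
The set $\{|f|<r\}$ contains the $cr$-neighborhood of $X_y$, so every component of $X_y$ has dimension $n$. Suppose $df$ has rank less than $m$ along some component. Near a general point of it, this set then extends to distance $c\sqrt r$ in one complex normal direction. Its volume is at least $cr^{2m-1}$, which is impossible. So the critical points are nowhere dense in $X_y$. By Fatou's lemma $\mu_y$ is finite, and (i) follows from \eqref{canonical}.

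Now let $m=1$, and write $X_y=\sum k_iY_i$ and $\omega_\can=a(z)\,\omega_E$. Near a general point of $Y_i$ we have $z=x_1^{k_i}$. By \eqref{can}, $a\geq c|z|^{2/k_j-2}$ for every $j$, whereas (iii) gives $a\leq C|z|^{2/k_i-2}$ for every $i$. Thus (iii) implies $X_y=kY$ with $Y$ reduced.

Whenever $X_y$ has this form, the normalized base change $z=w^k$ is an unramified cover $M$ of a neighborhood of $X_y$. The central fiber of $w$ on $M$ is reduced, and is an unramified cover of $Y$. The argument above, applied on $M$, shows that (iii) forces $Y$ to be normal and canonical. Conversely, if $Y$ is normal and canonical, then Theorem \ref{local} applies on $M$ and gives (ii), provided that $|\partial w|_\omega$ is bounded. To check this, let $\eta=r_0^2-|z|^2$ with $r_0$ small. Since $\tr_\omega f^*\omega_\Sigma\leq C$,
\[
\Box\big(\log(\eta^2|\partial w|_\omega^2)+|w|^2\big)\leq C\eta^{-2}-|\partial w|_\omega^2,
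\]
and the maximum principle gives $\eta^2|\partial w|_\omega^2\leq C$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{nonsmooth}]
Let $\e=e^{-t}$, and let $E\subset\ker df_p$ be a subspace of dimension $n+1$. Since $\omega^N\geq c\,\e^n\omega_0^N$ and $\omega\leq C\omega_0$, Fischer's inequality shows that the determinant of $\omega|_E$ is at least $c\,\e^n$. So some $\omega_0$-unit vector $Y\in E$ satisfies
\begin{equation}\label{lower}
|Y|^2_{\omega(t)}\geq c\,\e^{n/(n+1)} .
\end{equation}
As $f^*\omega_\can$ vanishes on $E$, this is the first assertion.

Suppose that $\omega(t_j)$ is bounded in $C^{2n+2}$ on a neighborhood of $p$, for some $t_j\to\infty$. Then $\vp(t_j)$ is bounded in $C^{2n+3}$ on a smaller one. Let $s$ be a local section of $f$ through a regular point of $X_{f(p)}$ in this smaller neighborhood. Near $p$, the function $w=\vp-\vp\circ s\circ f$ is bounded in $C^{2n+3}$ at the times $t_j$, and $|w|\leq C\e$ by Proposition \ref{C11}. By interpolation, $|\ddb w|\leq C\e^{(2n+1)/(2n+3)}$. On $E$ we have $\omega=\e\omega_0+\ddb w$. Since $\frac{2n+1}{2n+3}>\frac n{n+1}$, this contradicts \eqref{lower}.
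\end{proof}

\begin{proof}[Proof of Theorem \ref{CY}]
Write the Ricci-flat metrics as $\omega_\e=f^*\omega_\Sigma+\e\omega_0+\ddb\phi_\e$ with $\sup\phi_\e=0$. Then $\omega_\e^N=c_\e\e^n\Omega$, where $\Ric(\Omega)=0$ and $\log c_\e$ is bounded. By \cite{DP,EGZ,To}, $\phi_\e$ and $\tr_{\omega_\e}f^*\omega_\Sigma$ are uniformly bounded, and $\omega_\e$ converges weakly. With $\omega_\Sigma=\ddb v$ locally, apply Theorem \ref{local} with $\lambda=0$ to $\vp=\phi_\e+v+t\log c_\e$.
\end{proof}

\end{document}
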